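\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Garbling-Based Characterization of\\ Fair Two-Party Computation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which finite functions two players can compute with complete fairness, assuming oblivious transfer. The players may receive different outputs, and the outputs may be random and take any number of values. We define a total variation distance between a function and the signed garblings of its two one-sided versions, and we express it as a maximum over zero-sum games. A function is fair if and only if the distance is zero, which is a system of linear equations. Equivalently, the known obstruction derived from Cleve's theorem on coin tossing is the only one. A quantitative version characterizes fairness for families of functions of polynomial size. This solves the characterization problem raised by Gordon, Hazay, Katz and Lindell in 2008, which had been solved when both players receive the same single bit.
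\end{abstract}

\section{Introduction}

Timing matters whenever people who do not trust each other exchange information. Suppose that two players hold private inputs and want to evaluate a function of them. Cryptography lets them do so without disclosing anything but the outputs \citep{goldreich}. The general methods leave one attack open: the player who obtains her output first can walk away. A protocol that also withstands this attack is called fair. \citet{cleve} proved that there is no fair way to toss a coin, and for two decades this was thought to exclude all interesting functions. \citet{ghkl}, in work first presented in 2008, showed otherwise. They found fair protocols for the comparison of two numbers and for several other functions, and they asked which functions are fair.

The subsequent literature has isolated one obstruction. Some functions let each player extract a bit whose law the opponent cannot influence, in such a way that the two bits are correlated. These functions are called \emph{semi-balanced}, and Cleve's argument shows that they are not fair \citep{alr,ap,mak}. On the positive side, \citet{asharov} found large classes of fair functions, and \citet{abmo} proved that there is no other obstruction when both players receive the same bit. For players who receive different bits, they obtained a necessary condition and a sufficient condition that do not coincide. The closest work to ours is \citet{dm}, which treats arbitrary finite functions. It gives a general method to build fair protocols from constant-round protocols with weaker security, finds new fair functions, and leaves the characterization open. We know of no later solution.

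The difficulty is that a fair protocol has two tasks. At each moment, a player needs a provisional output to use if the opponent leaves. This output must be correlated with what the opponent has seen, in a way that cancels any advantage from leaving. It must also reveal nothing that the true output would not reveal. Can the two tasks conflict? Is there a second obstruction that appears only with richer outputs?

Our answer has a parallel in the comparison of information structures. \citet{gpr}, building on \citet{blackwell} and \citet{peski}, show that the largest gain in value from changing the information structure of a zero-sum game is a total variation distance. The distance is minimized over two garblings, one for each player. Their proof uses the minmax theorem and the fact that a garbling can also be read as a strategy, and the minimizing garblings then carry strategies from one structure to the other.

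We state our results through a distance modeled on theirs. A function has two one-sided versions, in which only one player receives an output. We let the other player garble each version, and we measure the distance from the function to the sum of the two results. Unlike in \citet{gpr}, our garblings also act on inputs and may have negative entries. Our first result expresses the distance as a maximum over zero-sum games. It implies that the distance is zero exactly when the function is not semi-balanced.

The main result is that \emph{every finite function at distance zero is fair}. Hence there is no second obstruction. In the proof, one garbling becomes the strategy of an honest player whose opponent has left. The other becomes the strategy of the simulator, who reproduces the opponent's attack in an ideal world. The new step is a protocol that makes signed garblings playable. One player is shown his outputs for \emph{all} possible inputs of the other, in a secret order, and this is repeated until a random stopping time. Before that time, his beliefs stay close to his prior and return to it after every pass. A signed garbling of such weak evidence is a probability distribution.

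Because the argument is quantitative, it also characterizes fairness for functions whose size grows polynomially with the security parameter. Further, it shows that privacy never stands in the way of fairness in this class: if a protocol without any privacy can prevent players from biasing the output by leaving, then a fair and private protocol exists.

Several other ingredients are borrowed. The hidden geometric stopping time and the implementation by authenticated shares come from \citet{ghkl}. Absorbing a small signed correction into a distribution over inputs is an important device in \citet{asharov} and \citet{abmo}. Our proof of necessity is a matrix form of Cleve's telescoping argument. For a single function, only sufficiency is new.

\section{Model}\label{sec:model}

A \emph{functionality} is a mapping $f=(f_1,f_2):X\times Y\times\Z_n\to A\times B$, where all sets are finite and nonempty. Player 1 (she) holds an input $x\in X$ and player 2 (he) holds $y\in Y$. A coin $r$ is drawn uniformly from $\Z_n$ and is not observed. Player $i$ is to receive $f_i(x,y,r)$. Deterministic functions correspond to $n=1$, and every finite random function with rational probabilities has this form. The \emph{size} of $f$ is $s=n|X||Y|$.

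A \emph{polynomial family} is a sequence $(f^\kappa)_{\kappa\ge1}$ of functionalities whose full tables can be computed in time polynomial in the security parameter $\kappa$. We view a single functionality as a constant family. A sequence is \emph{negligible} if it is $O(\kappa^{-c})$ for every $c$.

In a \emph{protocol}, two polynomial-time players with independent private coins send messages in turn. An honest player produces an output even if the opponent stops sending messages. The protocol is compared with an \emph{ideal world}, where each player hands an input to a trusted party. The trusted party replaces a missing or invalid input by a default one, evaluates $f$, and delivers both outputs. The protocol is \emph{fair} if:
\begin{itemize}
\item when both players are honest, the joint law of their outputs is negligibly close to the prescribed law;
\item for each polynomial-time adversary that controls one player and deviates arbitrarily, there is a polynomial-time \emph{simulator} that controls the same player in the ideal world and produces a simulated view, such that the pair (view, honest player's output) is indistinguishable in the two worlds.
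\end{itemize}
Indistinguishability is against polynomial-size circuits, and it is uniform in the inputs and in the auxiliary input of the adversary. This is the standard notion of \citet{ghkl}, also called complete fairness or full security. It includes privacy. A functionality, or a family, is fair if it has a fair protocol.

Let $I$ be the set of pairs $(x,a)$ such that $f_1(x,y,r)=a$ for some $y,r$. Define the set $J$ of pairs $(y,b)$ symmetrically. Then $|I|,|J|\le s$. We represent $f$ by the $I\times J$ matrix
\[
M(x,a;y,b)=\tfrac1n\,\big|\{r: f(x,y,r)=(a,b)\}\big|.
\]
Its \emph{one-sided versions} are the $I\times Y$ matrix $M_1$ and the $X\times J$ matrix $M_2$ given by
\[
M_1(x,a;y)=\sum_b M(x,a;y,b),\qquad M_2(x;y,b)=\sum_a M(x,a;y,b).
\]
For any matrix, $\|\cdot\|$ denotes the sum of the absolute values of its entries. We write $\langle\cdot,\cdot\rangle$ for the entrywise scalar product.

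A \emph{signed garbling} of player 1 is a real $I\times X$ matrix $G$. We read $G(x,a;x')$ as the weight with which she, holding $x$, submits $x'$ and outputs $a$ on her own. Applied to the version in which only player 2 receives an output, it produces $GM_2$. A signed garbling of player 2 is a real $Y\times J$ matrix $H$, and it produces $M_1H$. For $1\le K\le\infty$, we define
\begin{equation}\label{eq:d}
d_K(f)=\min_{G,H}\|M-GM_2-M_1H\|,
\end{equation}
where the entries of $G$ and $H$ are at most $K$ in absolute value. We call $d(f)=d_\infty(f)$ the \emph{garbling distance} of $f$. Clearly, $d_K(f)$ is nonincreasing in $K$ and equals $d(f)$ for large $K$.

\section{Characterization of the distance}\label{sec:distance}

A \emph{game} is a mapping $g:I\times J\to[-1,1]$. Each player reports an input and an output, and player 2 pays $g(x,a;y,b)$ to player 1. If the players draw their inputs uniformly, use $f$, and report truthfully, the expected payoff is proportional to $\langle g,M\rangle$.

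Suppose instead that player 1 submits $x'$, ignores her output, and reports $(x,a)$. Her expected payoff is then proportional to the entry $(x,a;x')$ of $gM_2^\top$. The entries of $M_1^\top g$ describe the same deviations of player 2. Say that $g$ is \emph{neutral} if $gM_2^\top=0$ and $M_1^\top g=0$.

\begin{thm}\label{thm:dual}
For each functionality $f$ and each $K<\infty$,
\[
d_K(f)=\max_{g}\Big(\langle g,M\rangle-K\|gM_2^\top\|-K\|M_1^\top g\|\Big).
\]
Moreover, $d(f)=\max\{\langle g,M\rangle: g\text{ is a neutral game}\}$.
\end{thm}

This is the counterpart of Theorem 1 of \citet{gpr}. Thus, either some neutral game gives a nonzero payoff to truthful play, or two garblings satisfy
\begin{equation}\label{eq:identity}
M=GM_2+M_1H.
\end{equation}

The first case is the known obstruction. A \emph{locking strategy} of a player consists of a distribution over her inputs and a random rule that turns her input and output into a bit, such that the law of the bit does not depend on the opponent's input. The functionality is \emph{semi-balanced} if the players have locking strategies whose bits are correlated \citep{mak,dm}.

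\begin{cor}\label{cor:semi}
$d(f)=0$ if and only if $f$ is not semi-balanced.
\end{cor}

\begin{example}\label{ex}
Suppose that both players receive $\one_{x\ne y}$. If $X=Y=\{1,2\}$, the game $g=(-1)^{a+b}$ is neutral and $\langle g,M\rangle=4$, so $d(f)>0$. If $X=\{1,2,3\}$ and $Y=\{1,2\}$, we obtain a fair function of \citet{ghkl}. Here (\ref{eq:identity}) holds with $H(y';y,b)=b(\one_{y'=y}-\frac12)$, with $G(3,1;x')=\one_{x'=3}$, and with
\[
G(x,1;x')=\tfrac12\one_{x'=3},\qquad G(x,0;x')=\one_{x'=x}-\tfrac12\one_{x'=3}\qquad\text{for }x=1,2.
\]
\end{example}

\section{Fair functionalities}\label{sec:fair}

\subsection{The problem of Gordon, Hazay, Katz and Lindell}

As in the earlier positive results, we assume that secure oblivious transfer exists. This is the case, for instance, if enhanced trapdoor permutations exist.

\begin{thm}\label{thm:main}
Assume that oblivious transfer exists.
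\begin{enumerate}
\item A functionality $f$ is fair if and only if $d(f)=0$, that is, if and only if it is not semi-balanced.
\item A polynomial family $(f^\kappa)$ is fair if and only if $d_{K(\kappa)}(f^\kappa)$ is negligible for some polynomial $K$.
\end{enumerate}
\end{thm}

The first part contains the characterization of \citet{abmo} for a common Boolean output. It also closes the gap that they left for different outputs, and it settles the general case studied by \citet{dm}. The assumption is used only for sufficiency.

\subsection{Quantitative bounds}

The theorem follows from two estimates. They show that $K$ measures the length of a protocol and $d_K(f)$ measures its error, up to polynomial factors.

The \emph{backup} of a player at some stage is the output she would produce if no further message reached her. In a \emph{stopping attack}, a player is either silent from the start, or follows the protocol on some input up to one of her messages, number $t$, and is silent afterwards. She either sends message $t$ in all cases, or withholds it exactly when her backup has a prescribed value.

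A protocol is \emph{$\varepsilon$-unbiased} if three conditions hold. First, the law of the outputs of honest players is within $\varepsilon$ of $M$ in every entry. Second, for each stopping attack of player 1 there is $\sigma\in\Delta(X)$ such that
\[
\Big|\Prob(\text{player 2 outputs }b\text{ on input }y)-\sum_{x'}\sigma(x')M_2(x';y,b)\Big|\le\varepsilon\quad\text{for all }(y,b)\in J.
\]
Third, the symmetric condition holds for attacks of player 2. No privacy is required.

\begin{prop}\label{prop:lower}
If $f$ has an $\varepsilon$-unbiased protocol with $R$ messages, then
\[
d_{R+1}(f)\le 2s^2(R+1)\,\varepsilon.
\]
\end{prop}

We state the converse for \emph{dealer protocols}. A trusted dealer receives the two inputs and draws a list of messages, addressed alternately to player 2 and player 1. It delivers them one at a time. A corrupted player chooses his input freely. He may halt the dealer at the outset or after any message that he receives, and the honest player then computes an output from her input and the messages she has received. So the dealer does not prevent a player from leaving early, and it can be removed by standard means (Appendix~\ref{app:main}).

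A dealer protocol has \emph{error} at most $\varepsilon$ if the two requirements of fairness hold up to statistical distance $\varepsilon$, against adversaries of any computational power.

\begin{prop}\label{prop:upper}
For all integers $K,\ell\ge1$, the functionality $f$ has a dealer protocol with $O(s^3K\ell)$ messages and error at most $2d_K(f)+e^{-\ell}$.
\end{prop}

\subsection{Comments on the proof}

For Proposition~\ref{prop:lower}, consider the joint law of the two backups. It starts as a product and ends near $M$. A message of player 1 changes only the backup of player 2. Since she could have withheld that message, the change is approximately of the form $G_tM_2$. Likewise, a message of player 2 contributes a term $M_1H_t$. Adding the changes gives (\ref{eq:identity}) up to a small error.

For Proposition~\ref{prop:upper}, suppose that $f$ is deterministic and that (\ref{eq:identity}) holds exactly. Let $\alpha_x$ be the law of player 1's output against a uniform input. We can normalize $G$ so that $\sum_aG(x,a;x')=\one_{x'=x}$ and $\sum_{x'}G(x,a;x')=\alpha_x(a)$.

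The dealer goes through all $x'\in X$ in a secret random order and gives player 2 the backup $f_2(x',y)$ at each step. When it reaches the true input $x$, it stops with a small probability $\eta$ and gives player 1 her output. If the pass ends without a stop, a new pass begins. Player 1 gains nothing from leaving. She learns nothing about $y$ until player 2 holds the correct output, and leaving earlier amounts to submitting another input.

Player 2 does learn something, because each step without a stop is evidence against the value that he has just seen. Let $S$ be the set of inputs already visited in the current pass. Under input $x'$, the pass gets this far with probability $1-\eta\one_S(x')$. Player 1's backup is obtained by applying the garbling $G$ to this vector of probabilities:
\begin{equation}\label{eq:backup}
\alpha_x^S(a)=\frac{\sum_{x'}G(x,a;x')\big(1-\eta\one_S(x')\big)}{1-\eta\one_S(x)}.
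\end{equation}
Although $G$ is signed, $\alpha^S_x$ is a probability distribution for small $\eta$, because it is close to $\alpha_x$. In Example~\ref{ex}, one can take $\eta=1/2$.

When we compute the joint law of player 2's view and player 1's output, the denominator in (\ref{eq:backup}) cancels, and what remains is a linear function of $GM_2$. By (\ref{eq:identity}), $GM_2=M-M_1H$. The right-hand side involves only actions of player 2 in the ideal world, so it defines the simulator.

It is important that each pass visits each input exactly once. The evidence then disappears at the end of the pass, and it cannot accumulate until (\ref{eq:backup}) becomes negative. For random functionalities, a pass also runs through all shifts of the hidden coin.

\section{Applications}

We maintain the assumption that oblivious transfer exists.

\subsection{Deciding fairness}

Equation (\ref{eq:identity}) is linear in $(G,H)$. Hence fairness of a functionality can be decided in time polynomial in its table, and any solution yields a protocol. By a theorem of \citet{roth}, the equation is solvable if and only if
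\[
\rank\begin{pmatrix}M_1&M\\0&M_2\end{pmatrix}=\rank M_1+\rank M_2.
\]

\subsection{The number of messages}

The two propositions leave no room for intermediate rates of convergence.

\begin{cor}
Fix a functionality $f$. If $d(f)=0$, then $f$ has dealer protocols with $R$ messages and error $e^{-\Omega(R)}$. If $d(f)>0$, then every $\varepsilon$-unbiased protocol with $R$ messages has $\varepsilon\ge d(f)/(2s^2(R+1))$.
\end{cor}

In the first case, any number of messages in $\omega(\log\kappa)$ suffices after the set-up phase of Appendix~\ref{app:main}. This cannot be improved in general, since \citet{ghkl} show that $\omega(\log\kappa)$ rounds are needed for the fair function in Example~\ref{ex}. In the second case, an error of order $1/R$ is attained by the protocols of \citet{gk}.

\subsection{Fairness and privacy}

Proposition~\ref{prop:lower} does not use privacy, whereas Proposition~\ref{prop:upper} provides it.

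\begin{cor}
A polynomial family is fair if and only if it has a protocol that is $\varepsilon$-unbiased for some negligible $\varepsilon$.
\end{cor}

The protocol in the corollary may disclose both inputs, and it may fail against every deviation other than a stopping attack.

\subsection{Who moves first}

The distance is symmetric in the players, but our dealer protocol is not. Its messages to player 1 are independent of $y$ until the one that contains her output. By symmetry, every fair functionality also has a dealer protocol with the roles reversed. The order of the players therefore has no effect on which functionalities can be computed.

\section{Conclusion}

A finite two-party functionality is fair exactly when it is a sum of two signed garblings of its one-sided versions. When the decomposition fails, a zero-sum game certifies that every protocol can be attacked. When it holds, the two garblings give a protocol and its simulator.

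Our protocol enumerates the inputs of one player and the values of the coin. It therefore does not cover families in which these sets have superpolynomial size. We have also not considered three or more players, where the remaining players must continue together after one of them leaves.

\appendix

\section{Proofs of Section~\ref{sec:distance}}

\subsection{Proof of Theorem~\ref{thm:dual}}

For every $I\times J$ matrix $N$, we have $\|N\|=\max_g\langle g,N\rangle$. Hence
\[
d_K(f)=\min_{G,H}\max_g\Big(\langle g,M\rangle-\langle gM_2^\top,G\rangle-\langle M_1^\top g,H\rangle\Big).
\]
If $K<\infty$, both strategy sets are compact and convex, and the payoff is affine in each of $g$ and $(G,H)$. By the minmax theorem, we can exchange the minimum and the maximum. Minimizing entry by entry over $G$ and $H$ gives the first formula.

For $K=\infty$, $d(f)$ is the distance from $M$ to the linear space $V=\{GM_2+M_1H\}$. By duality, it is the maximum of $\langle g,M\rangle$ over the games orthogonal to $V$. These are the neutral games.\qed

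\subsection{Proof of Corollary~\ref{cor:semi}}

Let $L_1=\{u\in\R^I:u^\top M_1=0\}$ and $L_2=\{v\in\R^J:M_2v=0\}$. A game is neutral if and only if its columns belong to $L_1$ and its rows to $L_2$. The matrices with this property are spanned by the products $uv^\top$ with $u\in L_1$ and $v\in L_2$. By Theorem~\ref{thm:dual}, $d(f)>0$ if and only if $u^\top Mv\ne0$ for some such $u,v$.

Suppose that $u^\top Mv\neq0$, and scale $u,v$ to have entries in $[-1,1]$. Let player 1 draw $x$ uniformly and choose the bit $1$ with probability $(1+u(x,a))/2$, and let player 2 do the same with $v$. Each bit is uniform whatever the opponent's input. Their covariance is $u^\top Mv/(4|X||Y|)\ne0$.

Conversely, take a locking strategy of player 1 with input law $p$ and probability $\phi(x,a)$ of the bit $1$. Let $c$ be the mean of the bit. Then $u(x,a)=p(x)(\phi(x,a)-c)$ belongs to $L_1$. Define $v\in L_2$ in the same way from a locking strategy of player 2. The covariance of the two bits is $u^\top Mv$.\qed

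\section{Proof of Proposition~\ref{prop:lower}}

Consider an honest execution on inputs $(x,y)$. Let $a_t$ and $b_t$ be the backups after $t$ messages, for $t=0,\dots,R$. Each is a function of the player's input, private coins and received messages. Define the $I\times J$ matrix
\[
W_t(x,a;y,b)=\Prob_{x,y}(a_t=a,\ b_t=b).
\]
We write $W\approx_\delta W'$ if all entries of $W-W'$ are at most $\delta$ in absolute value. By assumption, $W_R\approx_\varepsilon M$.

The backups $a_0$ and $b_0$ are independent, and the law of each depends only on the player's own input. If player 1 is silent from the start, player 2 outputs $b_0$. Let $\sigma$ be the distribution associated with this attack, and put $G_0(x,a;x')=\Prob_x(a_0=a)\sigma(x')$. Then $W_0\approx_\varepsilon G_0M_2$.

Suppose that message $t$ is sent by player 1, so that $a_t=a_{t-1}$. Fix $(x,a)\in I$ and consider two stopping attacks with input $x$. In the first, she sends message $t$, and player 2 outputs $b$ with probability $\Prob_{x,y}(b_t=b)$. In the second, she withholds it when $a_t=a$, and he outputs $b$ with probability
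\[
\Prob_{x,y}(a_t\ne a,\ b_t=b)+\Prob_{x,y}(a_t=a,\ b_{t-1}=b).
\]
The difference between the two probabilities is $(W_t-W_{t-1})(x,a;y,b)$. Let $\sigma$ and $\sigma'$ be the distributions associated with the two attacks, and put $G_t(x,a;\cdot)=\sigma-\sigma'$. Then $W_t-W_{t-1}\approx_{2\varepsilon}G_tM_2$.

In the same way, if message $t$ is sent by player 2, then $W_t-W_{t-1}\approx_{2\varepsilon}M_1H_t$ for some $H_t$. All entries of the matrices $G_t$ and $H_t$ lie in $[-1,1]$. Their sums $G$ and $H$ have entries bounded by $R+1$, and
\[
M\approx_{2(R+1)\varepsilon}GM_2+M_1H.
\]
The result follows because $M$ has at most $s^2$ entries.\qed

\section{Proof of Proposition~\ref{prop:upper}}\label{app:upper}

We first normalize the garblings. Then we define the protocol and construct a simulator for each player. Sums over outputs run over the pairs in $I$ or $J$. Let
\[
\alpha_x(a)=\frac1{|Y|}\sum_yM_1(x,a;y),\qquad \beta_y(b)=\frac1{|X|}\sum_xM_2(x;y,b).
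\]
For $(x,a)\in I$, we have $\alpha_x(a)\ge 1/(n|Y|)=|X|/s$.

\subsection{Normalization}

\begin{lem}\label{lem:norm}
There are signed garblings $G,H$ with entries at most $5sK$ in absolute value, and a matrix $N$ with $\|N\|\le4d_K(f)$, such that
\begin{gather}
M=GM_2+M_1H+N,\label{eq:approx}\\
\sum_aG(x,a;x')=\one_{x'=x},\qquad\sum_{x'}G(x,a;x')=\alpha_x(a),\label{eq:G}\\
\sum_{y'}H(y';y,b)=0,\qquad\sum_bH(y';y,b)=\one_{y'=y}-\frac1{|Y|}.\label{eq:H}
\end{gather}
\end{lem}

\begin{proof}
Write $M=G^*M_2+M_1H^*+N^*$, where $(G^*,H^*)$ attains the minimum in (\ref{eq:d}). Define
\begin{align*}
E(x';x,a)&=\one_{x'=x},& P(x,a;x')&=\one_{x'=x}\,\alpha_x(a),\\
F(y,b;y')&=\one_{y'=y},& Q(y';y,b)&=\one_{y'=y}\,\beta_y(b).
\end{align*}
Let $U_X$ be the $X\times X$ matrix with all entries $1/|X|$, and define $U_Y$ likewise. Then
\[
EM=M_2,\quad MF=M_1,\quad EP=\Id,\quad QF=\Id.
\]
All entries of $EM_1$ and $M_2F$ equal $1$, so $PEM_1=M_1U_Y$ and $M_2FQ=U_XM_2$.

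Multiply the decomposition of $M$ by $\Id-PE$ on the left and by $\Id-FQ$ on the right. The left-hand side becomes $M-PM_2-M_1(\Id-U_Y)Q$. The right-hand side becomes
\[
(\Id-PE)G^*(\Id-U_X)M_2+M_1(\Id-U_Y)H^*(\Id-FQ)+N,
\]
where $N=(\Id-PE)N^*(\Id-FQ)$. Thus (\ref{eq:approx}) holds with
\[
G=P+(\Id-PE)G^*(\Id-U_X),\qquad H=(\Id-U_Y)\big(Q+H^*(\Id-FQ)\big).
\]
We have $EG=\Id$, and the rows of $\Id-U_X$ sum to zero, which gives (\ref{eq:G}). The columns of $\Id-U_Y$ sum to zero, and $HF=\Id-U_Y$, which gives (\ref{eq:H}).

Multiplication by $PE$ on the left or by $FQ$ on the right does not increase $\|\cdot\|$. Hence $\|N\|\le4\|N^*\|$. Finally, the entries of $(\Id-PE)G^*$ and $H^*(\Id-FQ)$ are bounded by $(1+s)K\le2sK$. So those of $G$ and $H$ are bounded by $1+4sK\le5sK$.
\end{proof}

\subsection{The protocol}

Take $G,H,N$ from Lemma~\ref{lem:norm} and set $\eta=1/(6s^2K)$. For $S\subseteq X$, define $\alpha_x^S$ by (\ref{eq:backup}). By (\ref{eq:G}), its entries sum to $1$, and its numerator is
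\[
\alpha_x(a)-\eta\sum_{x'\in S}G(x,a;x')\ \ge\ \frac{|X|}s-5\eta sK|X|\ \ge\ 0.
\]
So $\alpha^S_x$ is a probability distribution. Also, $\alpha_x^\emptyset=\alpha_x^X=\alpha_x$.

The players draw their initial backups privately, from $\alpha_x$ and $\beta_y$. Each value received from the dealer replaces the recipient's backup. When the messages cease, each honest player outputs her or his backup.

The dealer draws $r\in\Z_n$ uniformly and runs at most $\ell/\eta$ \emph{passes}. For each pass, independently, it draws a uniform ordering of $X\times\Z_n$ and declares the pass \emph{live} with probability $\eta$. These draws are secret. It then treats the items $(x',e)\in X\times\Z_n$ in order:
\begin{enumerate}
\item It sends $f_2(x',y,r+e)$ to player 2.
\item If the pass is live and $(x',e)=(x,0)$, it \emph{finishes}. That is, it sends $f_1(x,y,r)$, marked as final, to player 1, and then a symbol ``end'' to player 2. This symbol does not change his backup, and all later messages are blank.
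\item Otherwise, it sends player 1 a fresh draw from $\alpha_x^S$. Here $S$ is the set of $x''$ such that $(x'',0)$ has been treated in this pass, including the current item.
\end{enumerate}
There are at most $2n|X|\ell/\eta+1=O(s^3K\ell)$ messages. Honest players obtain $f(x,y,r)$ unless no pass is live, which has probability $(1-\eta)^{\ell/\eta}\le e^{-\ell}$.

Each simulator below runs the adversary and plays the role of the dealer. We may condition on the adversary's coins and auxiliary input, and so treat it as deterministic. If it halts the dealer at the outset, the simulator submits a uniform input, which gives the honest player exactly the law of the initial backup. From now on, we exclude this case. We let $x$ and $y$ denote the inputs given to the dealer.

\subsection{Player 1 is corrupted}

Before the dealer finishes, its messages to player 1 depend only on $x$, the orderings, the live passes and fresh randomness. The simulator draws all of these itself.

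If the dealer finishes, the simulator submits $x$ and forwards the output it receives. In the protocol, player 2's backup is then $f_2(x,y,r)$, whatever player 1 does next. If the adversary halts earlier, or the passes run out, let $(x',e)$ be the last item treated. The simulator submits $x'$ and ignores its output. In the protocol, player 2 outputs $f_2(x',y,r+e)$.

The coin $r$ is uniform and independent of everything the simulator has drawn, and so is $r+e$. In both cases, the simulation is exact.

\subsection{Player 2 is corrupted}

Let $m_b$ be the number of pairs $(x',r')$ such that $f_2(x',y,r')=b$. For every $r$, exactly $m_b$ items $(x',e)$ have the \emph{label} $f_2(x',y,r+e)=b$. Therefore, the labels of a pass form a uniformly random word in which each $b$ occurs $m_b$ times. The law of this word depends on neither $x$ nor $r$. We also use the following symmetry:
\begin{quote}
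$(*)$ Given $r$ and the word, an item with label $b$ is equally likely to occupy each of the $m_b$ positions labelled $b$.
\end{quote}

Suppose that player 2 has seen $t\ge1$ labels of the current pass. Let $\theta_b\in[0,1]$ be the number of occurrences of $b$ among the first $t-1$ of them, divided by $m_b$. Define $\rho\in\R^Y$ by
\begin{equation}\label{eq:rho}
(1-\eta)\rho(y')=\frac1{|Y|}-\eta\one_{y'=y}+\eta\sum_b\theta_bH(y';y,b).
\end{equation}
By (\ref{eq:H}), the entries of $\rho$ sum to $1$. There are at most $n|X|$ labels, so the right-hand side is at least $1/|Y|-6\eta sKn|X|=0$. Thus $\rho$ is a probability distribution.

\emph{The simulator.} For each pass, the simulator draws a uniform word and declares the pass live with probability $\eta$.
\begin{itemize}
\item In a live pass, it first submits $y$ and obtains an output $b$. It picks one of the positions labelled $b$ uniformly. It shows the adversary the word up to this position, one label at a time, and then ``end'', unless the adversary halts before.
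\item In any other pass, it shows the word one label at a time. If the adversary halts, it submits an input drawn from the current $\rho$.
\end{itemize}
If the passes run out, it submits $y$.

We compare the two joint laws of the adversary's view and player 1's output $a$. Let $h$ be a sequence of labels that consists of $j$ full words and then $t\ge1$ labels of the next word, and suppose that the adversary does not halt at any proper prefix of $h$. Let $p(h)$ be the probability that a sequence of independent uniform words begins with $h$, and put $w(h)=(1-\eta)^jp(h)$. The factor $(1-\eta)^j$ is the probability that the first $j$ passes are not live.

\emph{Case 1: the adversary continues at $h$ and receives ``end''.} Let $b$ be the last label of $h$. In the protocol, the current pass must be live, $r$ must satisfy $f(x,y,r)=(a,b)$, and the item $(x,0)$ must be in position $t$. By $(*)$, the probability is
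\[
w(h)\,\eta\,M(x,a;y,b)/m_b.
\]
The probability in the ideal world is the same.

\emph{Case 2: the adversary halts at $h$.} Let $S$ be the set of $x''$ such that $(x'',0)$ is among the first $t-1$ items of the current pass. Given the ordering, the dealer does not finish at one of these items with probability $1-\eta\one_S(x)$. In that event, player 1's output has law $\alpha_x^S$. This holds for $t=1$ too, since $\alpha^\emptyset_x=\alpha_x^X=\alpha_x$. By (\ref{eq:backup}), the product of the two probabilities is
\[
\sum_{x'}G(x,a;x')\big(1-\eta\one_S(x')\big).
\]
By $(*)$, given $r$ and the labels, $x'\in S$ has probability $\theta_{f_2(x',y,r)}$. We average over the orderings and then over $r$. The probability of $(h,a)$ in the protocol is
\begin{equation}\label{eq:real}
w(h)\sum_b(1-\eta\theta_b)\,(GM_2)(x,a;y,b).
\end{equation}
In a live pass of the ideal world with output $b$, the chosen position is at least $t$ with probability $1-\theta_b$. So the probability of $(h,a)$ in the ideal world is
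\begin{equation}\label{eq:ideal}
w(h)\Big[\eta\sum_b(1-\theta_b)M(x,a;y,b)+(1-\eta)\sum_{y'}\rho(y')M_1(x,a;y')\Big].
\end{equation}
By (\ref{eq:H}) and (\ref{eq:rho}),
\[
(1-\eta)\rho(y')=(1-\eta)\one_{y'=y}-\sum_b(1-\eta\theta_b)H(y';y,b).
\]
Since $M_1(x,a;y)=\sum_bM(x,a;y,b)$, expression (\ref{eq:ideal}) is equal to
\[
w(h)\sum_b(1-\eta\theta_b)\,(M-M_1H)(x,a;y,b).
\]
By (\ref{eq:approx}), this differs from (\ref{eq:real}) by at most $p(h)\sum_b|N(x,a;y,b)|$. No sequence at which the adversary halts is a prefix of another, so their probabilities $p(h)$ sum to at most $1$. Summing over $h$ and $a$, the total absolute difference in this case is at most $\|N\|\le4d_K(f)$.

\emph{Case 3: the passes run out.} This has probability at most $e^{-\ell}$ in each world.

The statistical distance is half of the total absolute difference. It is therefore at most $2d_K(f)+e^{-\ell}$.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{app:main}

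Part 1 follows from part 2 and Corollary~\ref{cor:semi}, because $d_K(f)\ge d(f)$, with equality for large $K$. We prove part 2.

\subsection{Necessity}

Take a fair protocol with $R(\kappa)$ messages, where $R$ is a polynomial. All stopping attacks of a given player are carried out by a single polynomial-time adversary, which reads the parameters of the attack from its auxiliary input. For an attack of player 1, let $\sigma$ be the law of the input that the simulator submits. It does not depend on $y$. In the ideal world, player 2 outputs $b$ with probability $\sum_{x'}\sigma(x')M_2(x';y,b)$. The same applies to attacks of player 2.

A small circuit can test whether the honest output equals a given value. Hence the protocol is $\varepsilon(\kappa)$-unbiased for a negligible $\varepsilon$. The size of $f^\kappa$ is polynomial, so $d_{R(\kappa)+1}(f^\kappa)$ is negligible by Proposition~\ref{prop:lower}.

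\subsection{Sufficiency}

We may assume that $K$ takes positive integer values. Apply Proposition~\ref{prop:upper} to $f^\kappa$ with $K=K(\kappa)$ and $\ell=\kappa$. The dealer protocol has a polynomial number $R$ of messages and negligible error. Problem (\ref{eq:d}) is a linear program of polynomial size, so a fixed deterministic algorithm finds rational $G$ and $H$ in polynomial time. Each random draw in Appendix~\ref{app:upper} can then be made in polynomial time with error $2^{-\kappa}$. Thus the dealer and the simulators are efficient.

It remains to remove the dealer, which we do as in \citet{ghkl}. We use two published results.
\begin{itemize}
\item If oblivious transfer exists, every polynomial-time two-party functionality can be computed securely \emph{with abort} (\citealp{kilian}; \citealp[Chapter 7]{goldreich}). The definition is that of Section~\ref{sec:model}, except that the corrupted player sees his output first and may then prevent delivery of the other output.
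\item Security is preserved when a call to such an ideal functionality is replaced by a protocol that computes it securely \citep{canetti}.
\end{itemize}

The players begin by computing the following set-up functionality with abort. On inputs $(x,y)$, it draws the dealer's entire list of messages, encoded as bit strings of equal length. It writes each message as $u\oplus v$ with $u$ uniform, and draws a key for a pairwise independent hash function with $\kappa$-bit values. The intended recipient obtains $u$ and the key. The other player obtains $v$ and its hash value, which serves as a tag.

The players then send the pairs ($v$, tag) in the order of the list. If the set-up is aborted, or a pair is missing or has a wrong tag, the honest player outputs the current backup.

Consider an adversary against this protocol with an ideal set-up. His shares, keys and tags are uniform and independent of the messages. So an adversary against the dealer can imitate him as follows. It passes his input to the dealer and draws his set-up output itself. When the dealer delivers a message $z$, it shows him $v=z\oplus u$ with the correct tag. It halts the dealer as soon as he aborts the set-up or fails to send a pair exactly as he received it. The imitation is exact unless he forges a tag, which has probability at most $R\,2^{-\kappa}$.

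Applying the simulator of Appendix~\ref{app:upper} to this imitation gives a simulator with negligible error. By the two cited results, the protocol is fair.\qed

\end{document}
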